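\documentclass{amsart}

\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{conjecture}[theorem]{Conjecture}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\G}{\Gamma}
\newcommand{\La}{\Lambda}
\newcommand{\e}{\epsilon}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cY}{\mathcal{Y}}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\inte}{int}
\DeclareMathOperator{\sign}{sign}

\begin{document}

\title{Closing the Ends of Hyperbolic Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that if $f$ is an admissible quadratic form of signature $(n,1)$ over a totally real field $k\neq\QQ$, then every torsion-free convex cocompact subgroup of $\mathrm{O}^+(f,k)$ is contained in a cocompact lattice inside $\mathrm{O}^+(f,k)$.
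\end{abstract}

\maketitle

\section{Introduction}

In dimensions 2 and 3, a convex cocompact hyperbolic manifold is never far from a closed one. A surface may be doubled along the boundary of its convex core, and Brooks showed that the group of a 3-manifold lies in a cocompact lattice after an arbitrarily small deformation \cite{Brooks}. His argument needs deformations and reflection groups, both of which are scarce in higher dimensions. There it is a basic problem to decide which compact convex hyperbolic manifolds embed in closed ones (see \cite{MRS}). In this paper we show that all of them do, in every dimension, when the holonomy is rational. More precisely, let $G=\mathrm{O}^+(f,k)$, where $f$ is an admissible form over a totally real field $k\ne\QQ$. We prove that every torsion-free convex cocompact group $\G<G$ lies in a cocompact lattice $\La<G$, and that any given compact part of $\HH^n/\G$ may be embedded in $\HH^n/\La$ (Theorem \ref{closing}). We do not deform $\G$ or pass to a subgroup of finite index, and we do not assume that $\G$ splits or is cubulated. Moreover, any one end may be closed off while the others are left alone, if we allow several copies of the manifold (Theorem \ref{capping}).

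A group with integral entries already lies in an arithmetic lattice, and then the embedding statement follows from the separability theorem of Bergeron, Haglund and Wise \cite{BHW}. The difficulty is with denominators. Agol's ``inbreeding'' \cite{Agol06}, which builds on the construction of Gromov and Piatetski-Shapiro \cite{GPS}, puts certain very short translations into lattices of $G$ when $n=4$. It was extended to all dimensions in \cite{BT,BHW} and refined in \cite{DH}. Arithmetic manifolds, and some manifolds glued from arithmetic pieces, were embedded geodesically in \cite{KRS,KRiS}, and many plumbings were embedded in closed 4-manifolds in \cite{MRS}. These constructions start from integral groups or from pieces with totally geodesic boundary, and a general $\G$ provides neither.

Our proof has two parts. In Sections \ref{sec:sep}--\ref{sec:inbreed} we inbreed along hypersurfaces which are not totally geodesic. This handles the groups that can be cut into integral pieces by a hierarchy. In Section \ref{sec:ends} we triangulate an arbitrary end and close up the simplices by induction on their dimension. A scissors congruence argument then rearranges the top simplices into copies of $\HH^n$, to which the first part applies. This step uses a vanishing theorem of Borel and Yang, which Emery has applied to the volumes of lattices in $G$ \cite{Emery}. The last section records some consequences and what is left open.

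\section{Separability}\label{sec:sep}

Let $k\subset\RR$ be a totally real number field other than $\QQ$. Let $V$ be a $k$-vector space of dimension $n+1$ with an {\it admissible} quadratic form $f$. This means that $f$ has signature $(n,1)$ and its other Galois conjugates are positive definite. Call the two components of $\{f<0\}\subset V\otimes_k\RR$ the future and the past, and identify $\HH^n$ with the set of future rays. Let $G=G(V)$ be the group of isometries of $(V,f)$ preserving the future. Since $f$ is anisotropic, every subspace $F\subset V$ is nondegenerate. If $F$ contains a future vector it is again admissible, and we regard $G(F)$ as the subgroup of $G$ fixing $F^\perp$ pointwise.

For a discrete group $\G$, let $L(\G)$ be the limit set, $\Omega(\G)$ its complement in $\partial\HH^n$, and $D(\G)=\HH^n\cup\Omega(\G)$. We call $\G$ {\it convex cocompact} if it is torsion-free and acts cocompactly on $D(\G)$, or equivalently on some nonempty closed convex subset of $\HH^n$. This includes the trivial group and torsion-free cocompact lattices. The convex cocompact subgroups of such a group are its quasiconvex subgroups. If $A$ and $B$ are two of them, then so is $A\cap B$, and $L(A\cap B)=L(A)\cap L(B)$ \cite{SS}.

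A {\it marking} is a $\QQ$-basis of $V$, taken modulo the level 3 congruence subgroup of $\mathrm{GL}_d(\ZZ)$, where $d=\dim_\QQ V$. An element of $G$ fixes a marking if it preserves the $\ZZ$-span $A$ of the basis and acts trivially on $A/3A$. The common stabilizer of finitely many markings is a torsion-free cocompact arithmetic lattice. A subgroup of $G(F)$ fixes a marking of $F$ if and only if it fixes a marking of $V$: add a basis of $F^\perp$, or intersect $A$ with $F$.

A group is {\it virtually special} if a subgroup of finite index is the fundamental group of a compact special cube complex. We will use the following facts.

\begin{enumerate}
\item[(S1)] The stabilizer of a marking is virtually special \cite{BHW}.
\item[(S2)] If $\G\le\La$ are convex cocompact and $\La$ is virtually special, then $\G$ is virtually special and separable in $\La$ \cite{HW}. By Scott's criterion \cite{Scott}, any compact subset of $\HH^n/\G$ then embeds in $\HH^n/\La'$ for some $\La'\ge\G$ of finite index in $\La$.
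\item[(S3)] A word-hyperbolic group is virtually special if it is the fundamental group of a finite graph of groups with quasiconvex edge groups and virtually special vertex groups \cite[Thm. 13.3]{Wise}, \cite[Thm. 10.2]{Agol13}.
\item[(S4)] A torsion-free virtually special word-hyperbolic group $\La$ acts freely and cocompactly on a CAT(0) cube complex $\cY$ \cite{BW}. By \cite{Agol13} and \cite[Prop. 3.10, Thm. 4.2]{HW}, for some normal subgroup $\La_1$ of finite index, $\cY$ embeds as a convex subcomplex of the Davis complex $\Sigma$ of a right-angled Coxeter group $W$. The generators of $W$ are the hyperplanes of $\cY/\La_1$, and the embedding reads them off along edge paths. Since $\La/\La_1$ permutes the generators, the action of $\La$ extends to $\Sigma$. This makes $\La$ a subgroup of $W\rtimes(\La/\La_1)$, which acts on $\Sigma$ with finite vertex stabilizers.
\end{enumerate}

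The next lemma extends a properly embedded hypersurface in $\HH^n/C$ to a closed one, enlarging the group only near the ideal boundary of the hypersurface. It is an application of Scott's reflection trick \cite{Scott}, in the form given by Haglund \cite{Haglund}.

\begin{lemma}\label{wall}
Let $\La$ be a torsion-free, virtually special, cocompact lattice, and let $C\le\La$ be convex cocompact. Let $\phi:D(C)\to\RR$ be continuous and $C$-invariant. Let $N\subset D(C)$ be a $C$-invariant open set containing $Z=\Omega(C)\cap\phi^{-1}(0)$, and put $B=D(C)-N$. Then there is a convex cocompact group $S$ with $C\le S\le\La$, and a locally constant $S$-invariant function $s:\Omega(S)\to\{\pm1\}$, such that $B\subset D(S)$, $gB\cap B=\emptyset$ for $g\in S-C$, and $s=\sign\phi$ on $B\cap\Omega(C)$.
\end{lemma}

\begin{proof}
Take $\cY\subset\Sigma$ as in (S4), and identify subcomplexes with their vertex sets. An equivariant quasi-isometry lets us regard the vertices of $\cY$ as points of $\HH^n$. Fix one of them, $o$. Give the manifold with boundary $D(C)$ a $C$-invariant Riemannian metric, and let $N_\delta$ be the set of points at distance at most $\delta$ from $\Omega(C)$ where $|\phi|\le2\delta$. These closed sets decrease to $Z$, so $N_\delta\subset N$ for small $\delta$.

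Let $K\subset\cY$ be a $C$-cocompact convex subcomplex containing a large neighborhood of $Co$ \cite{Haglund}. Consider the hyperplanes $h$ of $\Sigma$ which bound $K$, meaning that they are dual to an edge with exactly one endpoint in $K$. Let $h^+$ be the side of $h$ not containing $K$. The sets $h^+\cap\cY$ are uniformly quasiconvex and far from $Co$, so they are small in the metric on $D(C)$. We may therefore assume that each lies within $\delta$ of $\Omega(C)$, and that $\phi$ varies by less than $\delta$ on it. Call $h$ {\it positive} if $h^+\cap\cY$ is nonempty and $\phi>\delta$ on it, and {\it negative} if it is nonempty and $\phi<-\delta$ on it. Call all other $h$ {\it neutral}, including those that miss $\cY$. If $h$ is neutral then $h^+\cap\cY\subset N_\delta$. If $h_1$ is positive and $h_2$ is negative, then $h_1^+\cap h_2^+\cap\cY=\emptyset$, so $h_1^+\cap h_2^+=\emptyset$ by the Helly property of convex subcomplexes. No edge joins $h_1^+$ to $h_2^+$, since it would be dual to both hyperplanes.

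As $W$ is right-angled, the reflections in the hyperplanes bounding $K$ generate a Coxeter group with fundamental chamber $K$. Let $W_0$ be the standard subgroup generated by the neutral reflections. Then $W_0K$ is convex, and $W_0$ has as fundamental chamber the set $P$ of vertices lying in no neutral $h^+$. The group $C$ normalizes $W_0$, and we put
$$S=\La\cap W_0C.$$
The groups $\La$ and $W_0C$ have finitely many orbits on $\cY$ and $W_0K$ respectively, and vertex stabilizers in $W\rtimes(\La/\La_1)$ are finite. So $S$ has finitely many orbits on the convex set $\cY\cap W_0K$, and $S$ is convex cocompact. An element of $S-C$ moves $o$ out of $P$, so
\begin{equation}\label{thin}
(S-C)\,o\subset N_\delta .
\end{equation}
Hence $L(S)\subset L(C)\cup N_\delta$ and $B\subset D(S)$.

A vertex of $P-K$ lies in $h^+$ for some positive or negative $h$, and we give it the sign of $h$. Give the vertices of $K$ the sign $0$, and extend to $\Sigma$ by $W_0$-invariance. The signs are $S$-invariant. An edge leaving $P$ joins a vertex to its reflection, so adjacent vertices never have opposite signs. Vertices of $\cY$ close to a point $\xi\in\Omega(S)$ are joined by geodesics close to $\xi$, and these miss $W_0K$. So they all have the same nonzero sign, which we define to be $s(\xi)$. If $\xi\in B$, these vertices lie outside $N_\delta$, hence in $P-K$, and so $s(\xi)=\sign\phi(\xi)$.

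It remains to see that $gB\subset N$ for all $g\in S-C$ once $\delta$ is small. Otherwise there are counterexamples $g_i$ with $\delta_i\to0$. Choose $g_i$ in its double coset $Cg_iC$ to minimize $d(o,g_io)$. Then $g_i^{\pm1}o$ lie in the Dirichlet domain of $C$ about $o$, which has compact closure in $D(C)$. By \eqref{thin} we may assume that $g_io\to z$ and $g_i^{-1}o\to z'$, with $z,z'\in Z$. Then $g_i\to z$ uniformly on the compact set $B\cup L(C)$, which does not contain $z'$. So $g_iB\subset N$ for large $i$, a contradiction.
\end{proof}

\section{Hierarchies}

A {\it splitting} of a convex cocompact group $\G$ is an action on an oriented tree, with finitely many orbits of cells (vertices and edges) and with convex cocompact edge stabilizers. We write $\G_x$ for the stabilizer of a cell $x$. Subtrees are always nonempty.

\begin{lemma}\label{convex}
Let $T$ be a splitting of $\G$, and let $K\subset\HH^n$ be a closed convex $\G$-cocompact set with nonempty interior. There is an equivariant, locally finite family of closed convex sets $Q_x\subset K$ with nonempty interior, indexed by the cells of $T$, such that $Q_x$ is $\G_x$-cocompact and
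\begin{itemize}
\item[$(*)$] for every nonempty connected set $A\subset K$, the cells $x$ for which $Q_x$ meets $A$ form a subtree.
\end{itemize}
In particular, the vertex stabilizers of a splitting are convex cocompact.
\end{lemma}

\begin{proof}
Since $\G$ acts freely and $T$ is contractible, there is an equivariant map $u:K\to T$. We make it surjective by altering it on finitely many orbits of small balls. Cut $T$ at the midpoints of its edges into closed stars. The preimages of the stars and midpoints form an invariant locally finite family of closed sets, so each is cocompact under its stabilizer.

A midpoint divides $T$ into two closed half-trees $\tau$. A geodesic with ends in $u^{-1}(\tau)$ can leave this set only between points in the preimage of the midpoint, which is quasiconvex. So the sets $u^{-1}(\tau)$ are uniformly quasiconvex. Let $A_\tau$ be the closed $1$-neighborhood in $K$ of the convex hull of $u^{-1}(\tau)$. It lies within a bounded distance of $u^{-1}(\tau)$. Let $Q_x$ be the intersection of the $A_\tau$ over all $\tau$ meeting $x$. Then $Q_x$ contains a neighborhood in $K$ of the preimage of the star or midpoint of $x$, and lies within a bounded distance of that preimage. The cells $x$ with $p\in Q_x$ are those which meet no $\tau$ with $p\notin A_\tau$, and they form a subtree. This is $(*)$ for a point. The general case follows because the $Q_x$ are closed and locally finite.
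\end{proof}

\begin{lemma}\label{subtree}
Let $T$ be a splitting of $\G$. Suppose that $\Delta\le\G$ preserves a subtree $T_0$, has finitely many orbits of cells in $T_0$, and has convex cocompact stabilizers $\Delta_x$ for all cells $x$ of $T_0$. Then $\Delta$ is convex cocompact.
\end{lemma}

\begin{proof}
Take the sets $Q_x$ of Lemma \ref{convex}. The union of those with $x$ in $T_0$ is convex. Indeed, suppose that a point $p$ outside it lies on a segment with ends in it. By $(*)$, both halves of the segment meet $Q_v$, where $v$ is the vertex of $T_0$ nearest to the subtree of $p$. Then $p\in Q_v$, a contradiction.

Fix a vertex $v_0$ of $T_0$ and $o\in Q_{v_0}$. The closed convex hull $H$ of $\Delta o$ lies in this union, so it suffices to show that $H\cap Q_x$ is $\Delta_x$-cocompact for each $x$ in $T_0$. This holds if every ideal accumulation point $\xi$ of $H\cap Q_x$ lies in $L(\Delta_x)$.

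Choose $d_i\in\Delta$ with $d_io\to\xi$, and segments $\alpha_i$ from points of $Q_x$ to $d_io$ which shrink to $\xi$. By $(*)$, $\alpha_i$ meets $Q_y$ for every cell $y$ on the path from $x$ to $d_iv_0$. Only finitely many $Q_y$ accumulate at $\xi$, because rays to $\xi$ are asymptotic and a unit ball meets boundedly many $Q_y$. So only finitely many cells lie on infinitely many of these paths. After passing to a subsequence, either the paths all end at one vertex $v$, or they all pass through one vertex $v$ and leave it by distinct edges $a_ie$, with $a_i\in\Delta_v$. In the first case $d_io\in\Delta_vd_1o$. In the second case the convex sets $a_iQ_e$ leave every compact set and meet $\alpha_i$, so they shrink to $\xi$. Either way $\xi\in L(\Delta_v)$. Therefore $\xi\in L(\Delta_v)\cap L(\G_x)=L(\Delta_v\cap\G_x)\subset L(\Delta_x)$.
\end{proof}

A {\it tower} of height $h\ge0$ is a sequence of oriented forests $\cF_0,\dots,\cF_h$ with the following data. The forest $\cF_0$ is a point. The components of $\cF_j$ are indexed by the vertices of $\cF_{j-1}$, and we write $T_z$ for the tree indexed by $z$. Each vertex of $\cF_h$ carries a marking. A {\it subtower} is a sequence of subforests which is a tower with the induced data.

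A {\it hierarchy} for a convex cocompact group $\G\le G$ is a tower on which $\G$ acts, respecting all the data, with finitely many orbits of cells and convex cocompact cell stabilizers. Thus a hierarchy of height $0$ is a marking fixed by $\G$. A hierarchy of height $h>0$ is a splitting, together with an equivariant choice of hierarchies of height $h-1$ for the vertex groups. We call $\G$ {\it hierarchical} if it has a hierarchy. For a subgroup of $G(F)$, it does not matter whether this is defined using $F$ or $V$. Note the following.

\begin{enumerate}
\item[(H1)] Let $C\le\G$ be convex cocompact. Any finitely many $C$-orbits of cells in a hierarchy for $\G$ lie in a subtower which is a hierarchy for $C$. We call this a {\it restriction}. It is built one level at a time, since the stabilizers in $C$ are convex cocompact, and a finitely generated group acting on a tree has arbitrarily large invariant subtrees with finite quotient.
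\item[(H2)] If $\G$ has a splitting with hierarchical vertex groups, then $\G$ is hierarchical. The heights are made equal by inserting one-point trees.
\item[(H3)] Hierarchical groups are virtually special, by (S1)--(S3).
\end{enumerate}

Let $T$ be a splitting of $\G$. A {\it family} over $T$ is an equivariant choice of hierarchies $\cH_x$ for the groups $\G_x$, all of the same height, and of embeddings $\cH_e\to\cH_v$ as subtowers whenever $v$ is an endpoint of $e$. Its {\it union} is obtained by gluing the $\cH_x$ along these embeddings. Part (b) below is a version of Guirardel's core \cite{Guirardel}.

\begin{lemma}\label{union}
{\rm(a)} The union of a family over $T$ is a hierarchy for $\G$, and contains each $\cH_x$ as a subtower. {\rm(b)} Every hierarchy for $\G$ is the union of a family over $T$.
\end{lemma}

\begin{proof}
(a) Since $T$ is a tree, each $\cH_x$ injects into the union, and a cell $y$ of the union belongs to $\cH_x$ for the cells $x$ of a subtree $T(y)$. For a vertex $z$, the graph $T_z$ is a union of trees glued along subtrees in the pattern of $T(z)$, so it is a tree. There are finitely many orbits of pairs $(x,y)$ with $y\in\cH_x$. So $\G_y$ has finitely many orbits on $T(y)$. Its stabilizers there are cell stabilizers of the hierarchies $\cH_x$, and so $\G_y$ is convex cocompact by Lemma \ref{subtree}.

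(b) Fix $K$ as in Lemma \ref{convex}, and let $Q_x$ be the resulting sets for $T$. Assign a convex set $Q'_y$ to each cell of the given hierarchy, as follows. Assign $K$ to the point $\cF_0$. Having assigned $Q'_z$ to a vertex $z$, apply Lemma \ref{convex} to $\G_z$, $T_z$ and $Q'_z$, making the choices equivariantly. Let $\cH_x$ consist of the cells $y$ such that $Q'_y$ meets $Q_x$. It is a subtower, by $(*)$ applied to the convex sets $Q'_z\cap Q_x$. It has finitely many $\G_x$-orbits of cells, by local finiteness. By $(*)$ applied to $Q'_y$, each cell $y$ lies in $\cH_x$ for a subtree of cells $x$. So the $\cH_x$ form a family whose union is the given hierarchy.
\end{proof}

\section{Inbreeding}\label{sec:inbreed}

We need a form of the Klein--Maskit combination theorem \cite{Maskit}. Let a group $\Pi$ act on an oriented tree with finitely many orbits of cells. Let $\rho:\Pi\to G$ be a homomorphism mapping each stabilizer $\Pi_x$ isomorphically to a convex cocompact group. Let $D_x$ denote either $D(\rho\Pi_x)$ for every cell $x$, or $\HH^n$ for every cell $x$. Write $\e,\bar\e$ for the two directions of an edge. Suppose that each $\e$ is equivariantly assigned a closed set $E_\e\subset D_\e$, which we call a {\it side}, such that:
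\begin{enumerate}
\item[(i)] the interiors of $E_\e$ and $E_{\bar\e}$ cover $D_\e$;
\item[(ii)] the sides $E_\e$, for $\e$ issuing from a vertex $v$, are disjoint subsets of $D_v$;
\item[(iii)] these sides are locally finite in $D_v$, the complement $R_v$ of their interiors is $\Pi_v$-cocompact, and each {\it band} $E_\e\cap E_{\bar\e}$ is $\Pi_\e$-cocompact.
\end{enumerate}
When $D_x=D(\rho\Pi_x)$, condition (iii) is automatic, since $\Pi_x$ acts properly and cocompactly on $D_x$. Let $U_v$ be the set of points of $D_v$ which lie in $\inte E_{\bar\e}$ for all $\e$ issuing from $v$.

\begin{lemma}\label{maskit}
If some $U_v$ is nonempty, then $\rho$ is injective and $\rho\Pi$ is convex cocompact. The $U_v$ form an open cover of $D(\rho\Pi)$, and two of them meet only if their vertices are adjacent. When $D_x=\HH^n$, the group $\rho\Pi$ is a cocompact lattice.
\end{lemma}

\begin{proof}
The complement of $U_v$ in $D_v$ is the union of the closed sets $D_\e-\inte E_{\bar\e}\subset E_\e$. So $U_v$ is open, and it contains $R_v$. If $\e,\e'$ are consecutive edges of a reduced path, then $E_{\e'}$ misses $E_{\bar\e}$ by (ii), and so lies in $E_\e$ by (i). Hence for a reduced path $\e_1,\dots,\e_l$ from $v$ to $w$ with $l\ge2$, the sets $E_{\bar\e_1}\supset U_v$ and $E_{\e_l}\supset U_w$ are disjoint. If $\e$ joins $v$ to $w$, then $U_v\cap U_w\subset E_\e\cap E_{\bar\e}\subset U_v\cup U_w$.

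Thus the sets $R_v$ and the bands form a locally finite closed cover of the open set $O=\bigcup U_v$. The stabilizer of each cell acts properly and cocompactly on the corresponding set, so $\Pi$ acts properly and cocompactly on $O$. It acts freely, since finite subgroups fix vertices. By cocompactness there is $r>0$ such that $O$ contains the hyperbolic $r$-ball about each point of $O\cap\HH^n$. So $O\supset\HH^n$, and $\rho$ is discrete and faithful. Finally, $O\subset D(\rho\Pi)$ by properness, and $O/\Pi$ is compact and open in the connected space $D(\rho\Pi)/\Pi$. So $O=D(\rho\Pi)$.
\end{proof}

\begin{theorem}\label{inbreed}
For $n\ge2$, every hierarchical subgroup of $G$ is contained in a hierarchical cocompact lattice $\La<G$.
\end{theorem}

\begin{proof}
An edge group inherits a hierarchy from each of its two ends, so we must treat several hierarchies at once.

Claim: If $\G$ has hierarchies $\cH_1,\dots,\cH_r$ of heights $h_1,\dots,h_r$, then there is a cocompact lattice $\La$, with $\G\le\La\le G$, which has hierarchies of the same heights containing the $\cH_i$ as $\G$-invariant subtowers.

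We induct on $\sum3^{h_i}$. If all the heights are zero, take the common stabilizer of the $r$ markings. Otherwise assume $h_1>0$. Then $\cH_1$ consists of a splitting $T$ and hierarchies $\cH_{1,v}$ of height $h_1-1$. For $i\ge2$, write $\cH_i$ as the union of a family $\cH_{i,x}$ over $T$. All choices below are made equivariantly.

The group of an edge $e=[v,w]$ has $r+1$ hierarchies: the $\cH_{i,e}$ for $i\ge2$, a restriction of $\cH_{1,v}$, and a restriction of $\cH_{1,w}$. Since $2\cdot3^{h_1-1}<3^{h_1}$, induction gives a cocompact lattice $\La_e\ge\G_e$ to which all of them extend. It is virtually special by (H3).

\smallskip
{\it Step 1: closing up the walls.} Let $u:D(\G)\to T$ be an equivariant surjective map. For an edge $e$, let $\phi_e$ be the composition of $u$ with the map $T\to[-1,1]$ which is linear on the middle third of $e$ and equals $\pm1$ on the two remaining parts of $T$. The preimage $M_e$ of the closed middle third is $\G_e$-cocompact, so it is closed in $D(\G_e)$. Each point of $D(\G_e)-M_e$ has a neighborhood which misses $M_e$ and meets $\HH^n$ in a connected set. So $\phi_e$ extends continuously to $D(\G_e)$. Apply Lemma \ref{wall} to $\G_e\le\La_e$, with $\phi=\phi_e$ and $B=B_e=\{|\phi_e|\ge\frac12\}$. We get a group $S_e$ and a function $s_e$. Restrict the $r+1$ hierarchies of $\La_e$ to $S_e$, so that they still contain those of $\G_e$.

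Let $\G'$ be the amalgam of $\G$ with one $S_e$ for each orbit of edges, along $\G_e$. In the tree of this amalgam, give the edge from $\G$ to $S_e$ the side $M_e$, and give its reverse the side $B_e$. Conditions (i) and (ii) hold by Lemma \ref{wall}, and $U_\G$ contains the preimages of the vertices of $T$. So by Lemma \ref{maskit}, $\G'$ is a convex cocompact subgroup of $G$.

The group $\G'$ also has a splitting $T'\supset T$, with the same quotient graph as $T$. Its edge groups are the $S_e$. Its vertex group $\G'_v$ is the amalgam of $\G_v$ with one $S_e$ for each $\G_v$-orbit of edges at $v$. By Lemma \ref{union}(a), $\G'_v$ has $r$ hierarchies, of heights $h_1-1,h_2,\dots,h_r$. The $i$th is the union of $\cH_{i,v}$ with the corresponding hierarchies of the $S_e$, and within it
\begin{equation}\label{meet}
\text{$\cH_{i,v}$ meets the hierarchy of $S_e$ exactly in $\cH_{i,e}$}\qquad(i\ge2).
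\end{equation}

What we have gained is an equivariant, locally constant map from $\Omega(\G')$ to the vertices of $T'$. On the ideal part of $U_\G$, send $\xi$ to the vertex nearest $u(\xi)$. On the ideal part of $U_{S_e}$, send $\xi$ to the endpoint of $e$ with sign $s_e(\xi)$. These rules agree on the overlap, which lies in $M_e\cap B_e$, and they extend by equivariance. Extend this map to an equivariant surjection $u':D(\G')\to T'$ which takes a neighborhood of $\Omega(\G')$ to the vertices. For a directed edge $\e$ of $T'$, let $E_\e\subset\HH^n$ be the preimage of the closed half-tree which begins one third of the way along $\e$. The band $E_\e\cap E_{\bar\e}$ is nonempty and stays away from $\Omega(\G')$. So it is cocompact under the edge group.

\smallskip
{\it Step 2: cutting and regluing.} By induction, $\G'_v$ lies in a cocompact lattice $\La_v$ to which its $r$ hierarchies extend. Let $K_v$ be a closed convex $\G'_v$-cocompact set containing the bands of all the edges at $v$. By (H3) and (S2), after passing to a subgroup of finite index we may assume that $\lambda K_v\cap K_v=\emptyset$ for $\lambda\in\La_v-\G'_v$.

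Call the $\La_v$-translates of the pairs $\{E_\e,E_{\bar\e}\}$, for $\e$ at $v$, {\it walls}. Their bands are disjoint and locally finite. Any two walls are nested, meaning that a side of one misses a side of the other. This is clear if their bands lie in the same translate of $K_v$. Suppose instead that they lie in different translates $K$ and $K'$. Since $K'$ is connected and misses the first band, it misses a side $E$ of the first wall. Likewise $K$ misses a side $E'$ of the second. The frontiers of $E$ and $E'$ lie in $K\cup K'$. So a path starting in $E\cap E'$ would stay there until it first met $K\cup K'$, which is impossible. Hence $E\cap E'=\emptyset$.

The walls are therefore the edges of a dual tree $\TT_v$ \cite{Dunwoody}. It is a splitting of $\La_v$ whose edge groups are conjugates of the $S_e$. The sides satisfy (i)--(iii) with $D_x=\HH^n$, because the bands and the regions between them form an invariant locally finite family and $\La_v$ is cocompact. A wall separating two of the bands in $K_v$ would have its own band in $K_v$, and those walls do not separate one another. So the sides $E_\e$, for $\e$ issuing from $v$ in $T'$, all issue from one vertex $\hat v$ of $\TT_v$. It is fixed by $\G'_v$.

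Form the $G$-graph $\bigsqcup G\times_{\La_v}\TT_v$, where $v$ runs over representatives of the orbits of vertices of $T'$. Its edge set is
$$G\times_{\G'}\{(e,v): e\text{ an edge of }T',\ v\text{ an endpoint of }e\}.$$
So the edges come in pairs $[g,e,v]$, $[g,e,w]$, where $e=[v,w]$, and the two edges of a pair have the same sides and the same stabilizer. Cut both at their midpoints and reconnect the halves crosswise, so that each new edge again has the two opposite sides. This gives a new $G$-graph, with the same vertices and the same sides issuing from each vertex. In it $\hat v$ is joined to $\hat w$, so $v\mapsto\hat v$ defines a $\G'$-equivariant immersion of $T'$.

Let $\TT\supset T'$ be the universal cover of the component containing the image. Let $\Pi$ be the group of pairs consisting of an element of $G$ preserving this component and a lift of its action to $\TT$. Then $\G'\le\Pi$, and the projection $\rho:\Pi\to G$ satisfies (i)--(iii) with $D_x=\HH^n$, since these conditions concern one vertex or edge at a time. The sets $U_{\hat v}$ are nonempty, since $\HH^n$ is connected and no side is all of $\HH^n$. By Lemma \ref{maskit}, $\La=\rho\Pi$ is a torsion-free cocompact lattice containing $\G$, and $\TT$ is a splitting of $\La$.

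\smallskip
{\it Step 3: the hierarchies of $\La$.} Each vertex group of $\TT$ is a convex cocompact subgroup of a conjugate of some $\La_v$. Restrict the $r$ hierarchies of that conjugate to it. Choose the restrictions to contain the hierarchies of the incident edge groups and, at $\hat v$, those of $\G'_v$. The tree $\TT$ and the first hierarchies of its vertex groups form a hierarchy of height $h_1$ containing $\cH_1$. For $i\ge2$, the $i$th hierarchies form a family over $\TT$. Its union is a hierarchy of height $h_i$ by Lemma \ref{union}(a), and $\cH_i$ maps to it. If cells of $\cH_{i,v}$ and $\cH_{i,w}$ have the same image, they are identified along the path from $v$ to $w$ in $T$. By \eqref{meet}, applied at each edge of this path in turn, they are already equal in $\cH_i$. So $\cH_i$ embeds, and the claim follows.
\end{proof}

\section{Ends}\label{sec:ends}

A {\it $G$-manifold} $X$ is a finite disjoint union of manifolds $\HH^n/\G$ with $\G\le G$ convex cocompact. Let $\overline X$ be the union of the compact manifolds $D(\G)/\G$. Conversely, a compact manifold modelled on the closed ball $\overline{\HH^n}$, with transition maps in $G$, is of this form, since its interior is complete. We call $X$ hierarchical if the groups of its components are.

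\begin{theorem}\label{closing}
Let $\G\le G$ be convex cocompact, and let $A\subset\HH^n/\G$ be compact. Then there is a torsion-free cocompact lattice $\La$, with $\G\le\La\le G$, such that the covering map $\HH^n/\G\to\HH^n/\La$ embeds $A$.
\end{theorem}

\begin{theorem}\label{capping}
Let $X$ be a $G$-manifold, let $Y$ be a union of components of $\partial\overline X$, and let $U$ be an open collar of $Y$ in $\overline X$. Then for some $m\ge1$ there is a $G$-manifold $X'$ containing $m$ disjoint copies of $X-U$, with relatively compact complement. If $X$ is hierarchical, then $X'$ may be chosen hierarchical.
\end{theorem}

We call the closure of the complement a {\it cap}. Theorem \ref{closing} follows from Theorem \ref{capping}, by taking $Y$ to be the whole boundary and $U$ to miss $A$. Then $X'$ is closed, and $X-U$ carries the group $\G$, so we may take a component of $X'$ containing a copy of $X-U$.

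We first triangulate the end. By a {\it simplex} $\sigma$ we mean the cone in $V\otimes_k\RR$ spanned by linearly independent vectors of $V$, with its rays numbered by distinct integers. Let $F_\sigma$ be its span, $\dim\sigma=\dim F_\sigma-1$, and $P(\sigma)=\sigma\cap\HH^n$. The group $G$ acts on simplices, preserving the numbers. Since $f$ is anisotropic, an element fixing $\sigma$ is the identity on $F_\sigma$, and every face of a simplex is transverse to $\partial\HH^n$. Call an $n$-simplex {\it essential} if it meets $\partial\HH^n$. An inessential one lies in $\HH^n$ or misses $\overline{\HH^n}$. A {\it fan} is a finite simplicial complex of simplices which fills $V\otimes_k\RR$. It gives a decomposition of $\HH^n$.

The ball $\overline{\HH^n}$ lies in the sphere of rays in $V\otimes_k\RR$, so $\overline X$ extends a little past its boundary to a manifold modelled on this sphere \cite{CEG}. Take a fine smooth triangulation of a thin two-sided collar of $Y$, straighten its simplices \cite{Munkres}, move its vertices slightly to rational rays, and number them. We get a finite complex $\cA$ of simplices, glued by elements of $G$, which is a neighborhood of $Y$. Its boundary has an {\it inner} part contained in $U\cap X$, and an {\it outer} part disjoint from $\overline X$. We may assume that both parts are full subcomplexes.

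The next lemma says that, near infinity, a multiple of $Y$ is stably scissors congruent to copies of $\partial\HH^n$. The use of complexes of generic configurations is standard in that subject \cite{Dupont}.

\begin{lemma}\label{fans}
Let $n\ge2$. There are an integer $l\ge1$ and fans $\Phi_1,\dots,\Phi_a$, $\Psi_1,\dots,\Psi_b$ with the following property. Each $G$-orbit of essential simplices occurs as often in $\Psi_1\sqcup\dots\sqcup\Psi_b$ as it does in the disjoint union of $\Phi_1,\dots,\Phi_a$ and $l$ copies of $\cA$.
\end{lemma}

\begin{proof}
Let $\QQ^t$ be $\QQ$ with $G$ acting by the determinant. We first note that
\begin{equation}\label{vanish}
H_{n-1}(G;\QQ^t)=0.
\end{equation}
If $\mathbf G$ is a simply connected, absolutely almost simple group over a number field, then the real cohomology of its group of rational points equals the continuous cohomology of the product of its archimedean completions \cite[Thm. 2.1]{BY}. The anisotropic case, which is all we need, is \cite[XIII.3.9]{BoW}. This applies to $\Spin(f)$, which for $n=3$ is the restriction of scalars of such a group. The continuous cohomology in question is that of the compact dual $S^n$, so $H_{n-1}(\Spin(f)(k);\QQ)=0$. The map $\Spin(f)(k)\to G$ has kernel of order 2 and normal image, and by the spinor norm its cokernel is locally finite. This gives \eqref{vanish}.

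Let $\mathcal P$ be the $\QQ$-vector space spanned by symbols $[\sigma]$, one for each orbit of $n$-simplices. We impose the relations that $[\sigma]=0$ if $\sigma$ is inessential, and that the sum over any fan is zero. After clearing denominators, the lemma says that $\sum_{\sigma\in\cA}[\sigma]=0$ in $\mathcal P$.

Let $\cC$ be the abstract simplicial complex whose cells are the finite sets of rational rays with distinct numbers, any $n+1$ or fewer of which are independent. It is acyclic, since a finite subcomplex is coned off by a generic ray with a new number. For the same reason, the subcomplex spanned by the future rays is acyclic, and so is the subcomplex spanned by the past rays together with the vertices of any one cell. On oriented $n$-cells, define
$$\omega(v_0,\dots,v_n)=\sign\det(v_0,\dots,v_n)\,[\sigma]\in\mathcal P,$$
where $\sigma$ is the simplex spanned by the $v_i$. Then $\omega(gc)=\det(g)\,\omega(c)$ for $g\in G$.

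Claim: $\omega\circ\partial=0$.

The vertices of an $(n+1)$-cell satisfy one relation $\sum a_iv_i=0$, with all $a_i\ne0$. Let $\sigma_i$ be the simplex omitting $v_i$. By Cramer's rule, $\omega$ of the boundary is
$$\pm\Big(\sum_{a_i>0}[\sigma_i]-\sum_{a_i<0}[\sigma_i]\Big).$$
If the $a_i$ all have the same sign, the $\sigma_i$ form a fan. Otherwise the $v_i$ span a cone $Q$ containing no line, and the two sums are over two triangulations of $Q$ which agree on $\partial Q$. Join $\partial Q$ to the negative of a rational interior ray of $Q$. This completes both triangulations to fans by adding the same simplices. So the two sums are equal, proving the claim.

Let $\tilde\cA\to\cA$ be the principal $G$-bundle given by the holonomy. The developing map gives an equivariant chain map $\phi$ from $\tilde\cA$ to $\cC$. We use chains of $\cA$ with coefficients in $\QQ^t$, so that $\omega\phi$ is defined on them. The fundamental chain $z$ satisfies $\omega\phi(z)=\sum_{\sigma\in\cA}[\sigma]$. By \eqref{vanish}, the inner part of $\partial z$ becomes a boundary once we attach free orbits of cells to the inner boundary of $\tilde\cA$. So $z$ extends to a chain $z'$ whose boundary is outer. Extend $\phi$ equivariantly over the new cells, with values in the future subcomplex. Future simplices are inessential, so $\omega\phi(z')=\omega\phi(z)$.

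By the acyclic carrier theorem, there is a second equivariant chain map $\psi$ which agrees with $\phi$ on the outer boundary, and which carries each cell into the subcomplex spanned by its outer vertices and the past rays. A simplex in this subcomplex misses $\overline{\HH^n}$. For suppose that $x+p$ is a nonzero vector in the closed future cone, where $x$ lies in an outer simplex and $p$ is past or zero. Then $x$ is also such a vector, which it is not. Hence $\omega\psi=0$. As $\cC$ is acyclic, there is an equivariant chain homotopy $h$ from $\psi$ to $\phi$ which vanishes on the outer boundary. Then
$$\omega\phi(z')=\omega\psi(z')+\omega\partial h(z')+\omega h(\partial z')=0.\qedhere$$
\end{proof}

By a {\it convex manifold} we mean a complete hyperbolic manifold with locally convex boundary, with transition maps in some $G(F)$, which becomes compact when its ideal points are added. This includes $G$-manifolds. The universal cover of a component is a convex subset of hyperbolic space \cite{CEG}. So the holonomy of a component is faithful and convex cocompact, and maps which respect holonomy are $\pi_1$-injective. Van Kampen's theorem and (H2) give the following.
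\begin{itemize}
\item[$(\dagger)$] Suppose that a convex manifold is homotopy equivalent to the double mapping cylinder of maps $A_1\leftarrow A_0\to A_2$ of convex manifolds, with all maps respecting holonomy. If $A_1$ and $A_2$ are hierarchical, then so is it.
\end{itemize}

\begin{proof}[Proof of Theorem \ref{capping}]
We induct on $n$, for all admissible spaces over $k$ at once. If $n=1$, take two copies of $X$. Cut each ray ending in $Y$ at a rational point of $U$, and glue it to its copy by the reflection in that point. The resulting groups are trivial or infinite cyclic, hence hierarchical.

Now let $n\ge2$. Take $\cA$ as above and the fans of Lemma \ref{fans}. Below, $\sigma$ and $\tau$ range over the finitely many orbits of simplices, of all dimensions, which occur in these complexes.

\smallskip
{\it Step 1: closing up the faces.} For $j=0,\dots,n-1$, we construct an integer $m_j\ge1$ and convex manifolds with corners $P_j(\sigma)$, possibly disconnected, such that:
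\begin{enumerate}
\item[(a)] $P_j(\sigma)$ depends only on the orbit of $\sigma$, and its faces are identified compatibly with the $P_j(\tau)$, for $\tau$ a face of $\sigma$.
\item[(b)] Along the interior of the face $P_j(\tau)$, including its ideal points, $P_j(\sigma)$ is modelled on $(\sigma+F_\tau)\cap\overline{\HH^n}$, with transition maps in $G(F_\tau)$. Here $\tau=\sigma$ is allowed.
\item[(c)] $P_j(\sigma)$ is compact if $\dim\sigma\le j$. It consists of $m_j$ numbered copies of $P(\sigma)$ if $P(\sigma)$ is compact.
\item[(d)] $P_j(\sigma)$ is hierarchical.
\end{enumerate}
Start with $P_0(\sigma)=P(\sigma)$ and $m_0=1$. Suppose that $P_{j-1}$ has been constructed, and let $\dim\tau=j$. Then $P_{j-1}(\tau)$ has compact boundary. So it lies in the hierarchical $G(F_\tau)$-manifold with the same groups, and its ideal boundary $Y_\tau$ is a union of boundary components of that manifold. Let $U_\tau$ be a small collar of $Y_\tau$. By the theorem in dimension $j<n$, there is a cap $W_\tau$ for $m$ copies of $U_\tau$. We take it to be empty if $Y_\tau$ is. By taking disjoint copies of caps, we may use the same $m$ for all $\tau$. Let $m_j=mm_{j-1}$, and let $P_j(\tau)$ be the union of $W_\tau$ with $m$ copies of $P_{j-1}(\tau)-U_\tau$. It is a compact convex submanifold of a hierarchical manifold, so it is hierarchical by (H1). For simplices of dimension less than $j$, simply take $m$ copies.

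Now let $\sigma$ have $\tau$ as a proper face. Orthogonal projection to $F_\tau$ fibers $(\sigma+F_\tau)\cap\HH^n$ over $F_\tau\cap\HH^n$, and the fiber is a cone determined by the projection of $\sigma$ to $F_\tau^\perp$. The group $G(F_\tau)$ acts trivially on $F_\tau^\perp$. So any manifold $A$ modelled on $F_\tau\cap\HH^n$, with transition maps in $G(F_\tau)$, has a thickening $A^\sigma$, which is a product bundle over $A$ with this fiber. The projection extends to $\overline{\HH^n}$, and the fiber over an ideal point is a single point. Hence, by (b) and the compactness of $Y_\tau$, the sets $U_\tau^\sigma$ for small $U_\tau$ are arbitrarily small neighborhoods of $Y_\tau$ in the compactification of $P_{j-1}(\sigma)$. The faces of lower dimension are compact, so $Y_\tau$ is disjoint from the closure of every face not containing $\tau$. We choose the $U_\tau$ so small that the $U_\tau^\sigma$ also miss these faces, and are disjoint from each other.

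Define $P_j(\sigma)$ by taking $m$ copies of $P_{j-1}(\sigma)$ and, for each $j$-dimensional face $\tau$, replacing the $m$ copies of $U_\tau^\sigma$ with $W_\tau^\sigma$. Properties (a)--(c) are immediate. Up to homotopy, $P_j(\sigma)$ is the union of $m$ copies of $P_{j-1}(\sigma)$ with the $P_j(\tau)$, along $m$ copies of each $P_{j-1}(\tau)$. So (d) follows from $(\dagger)$.

\smallskip
{\it Step 2: assembling the pieces.} Given one of our fans $\Phi$, glue the $P_j(\sigma)$ in the pattern of $\Phi$ to get a space $\Phi^{(j)}$. Do the same for $\cA$, and attach $m_j$ copies of the untriangulated part of $X$ along the inner boundary, using (c). Call the result $X^{(j)}$. Thus $\Phi^{(0)}=\HH^n$ and $X^{(0)}=X$.

The normal cones of the simplices around $\tau$ fill $F_\tau^\perp$. So by (b) these spaces are modelled on $\overline{\HH^n}$, and they are compact once ideal points are added. They are therefore $G$-manifolds. Up to homotopy, each is obtained from $m$ copies of the previous one by attaching the $P_j(\tau)$ along copies of the $P_{j-1}(\tau)$. So by $(\dagger)$, $\Phi^{(j)}$ is hierarchical, and $X^{(j)}$ is hierarchical if $X$ is. Also $X^{(j)}$ contains $m_j$ disjoint copies of $X-U$.

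\smallskip
{\it Step 3: the cap.} For each essential $\sigma$, the manifold $P_{n-1}(\sigma)$ has compact boundary. Choose a collar $U_\sigma$ of its ideal boundary, away from its faces and depending only on the orbit of $\sigma$. Put
$$\Psi=\Psi_1^{(n-1)}\sqcup\dots\sqcup\Psi_b^{(n-1)},\qquad
Z=\Phi_1^{(n-1)}\sqcup\dots\sqcup\Phi_a^{(n-1)}\sqcup l\,X^{(n-1)} .$$
The collars $U_\sigma$ account for all the ends of $\Psi$. They account for all the ends of $Z$, except for the copies of the ends of $X$ outside $Y$. By Lemma \ref{fans}, there is a bijection between the essential simplices on the two sides which preserves orbits. It matches the pieces $P_{n-1}(\sigma)$ of $\Psi$ isometrically with those of $Z$.

Since $\Psi$ is hierarchical, Theorem \ref{inbreed}, (H3) and (S2) apply to each of its components. So a neighborhood of the compact manifold $\Psi-\bigcup U_\sigma$ embeds in a closed hierarchical $G$-manifold $M$. Let $W$ be the closure of the complement of $\Psi-\bigcup U_\sigma$ in $M$. Remove the collars $U_\sigma$ from $Z$, and glue in $W$ using the bijection. The result is a $G$-manifold $X'$. It contains $lm_{n-1}$ copies of $X-U$, with relatively compact complement.

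Finally, suppose that $X$ is hierarchical, so that $Z$ is. Let $W^+$ be obtained from $W$ by attaching the pieces $P_{n-1}(\sigma)-U_\sigma$, for the essential simplices of the $\Psi_i$, along the frontiers of the $U_\sigma$ only. It is a compact convex manifold with a local isometry to $M$, so it is hierarchical by (H1). Up to homotopy, $X'$ is the union of $Z$ and $W^+$ along the $P_{n-1}(\sigma)$. So $X'$ is hierarchical by $(\dagger)$, which completes the induction.
\end{proof}

\section{Conclusion}

\begin{conjecture}
Let $f$ be a rational quadratic form of signature $(n,1)$. Every torsion-free geometrically finite subgroup of $\mathrm{O}^+(f,\QQ)$ is contained in a lattice inside $\mathrm{O}^+(f,\QQ)$.
\end{conjecture}

We used the hypothesis $k\ne\QQ$ to make the arithmetic quotients compact and the simplices transverse to the sphere at infinity. Over $\QQ$, the caps of the faces would have cusps. Some arithmetic hypothesis is certainly needed in Theorem \ref{closing}, since for $n\geq3$ rigidity forces the traces in a cocompact lattice to be algebraic. We do not know whether algebraic traces suffice when $n\ge4$. Our caps are assembled from pieces of arithmetic manifolds defined over $k$, so they do not reach that far.

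The theorems of Section \ref{sec:ends} have the following consequences.

\begin{theorem}
\mbox{}
\begin{enumerate}
\item A closed hyperbolic $n$-manifold with holonomy in $G$ embeds as a totally geodesic submanifold of a closed hyperbolic manifold of any larger dimension.
\item If $\G\le G$ is convex cocompact and $Y$ is a component of $\Omega(\G)/\G$, then a disjoint union of copies of $Y$ is the entire conformal boundary of a convex cocompact hyperbolic manifold.
\item Let $\G<\Isom(\HH^n)$ be convex cocompact. Suppose that the inclusion is a limit of representations $\rho_i$ with images in groups $G(V_i)$, for admissible spaces $V_i$ over totally real fields other than $\QQ$. Then $\HH^n/\G$ is a geometric limit of closed hyperbolic manifolds.
\end{enumerate}
\end{theorem}

\begin{proof}
For (1), add a sum of squares to $f$, and apply Theorem \ref{closing} to the same group in the larger space. For (2), apply Theorem \ref{capping} to all the boundary components other than $Y$. For (3), convex cocompactness is stable under small deformations \cite{CEG}. So for large $i$ the $\rho_i$ are faithful and convex cocompact, and their quotients converge geometrically to $\HH^n/\G$. Apply Theorem \ref{closing} to a ball of radius $i$ in $\HH^n/\rho_i(\G)$.
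\end{proof}

The lattices of Theorem \ref{closing} lie in $G$, so they are quasi-arithmetic. For $n\geq2$, such a lattice is non-arithmetic as soon as $\G$ contains an element whose trace is not an algebraic integer. The simplest case is that of a cyclic group. Since $G$ is dense in $\Isom(\HH^n)$, this case recovers the short geodesics of \cite{Agol06,BT,BHW}, with any rotational part approximately prescribed. At the other extreme, it is not known whether every convex cocompact subgroup of $G$ is virtually special, or has separable quasiconvex subgroups. Both properties pass to quasiconvex subgroups, so by Theorem \ref{closing} a counterexample to either would give a closed hyperbolic manifold which is also a counterexample.

\begin{thebibliography}{99}

\bibitem{Agol06}
I.~Agol, \emph{Systoles of hyperbolic 4-manifolds}, arXiv:math/0612290 (2006).

\bibitem{Agol13}
I.~Agol, \emph{The virtual Haken conjecture}, with an appendix by I.~Agol, D.~Groves and J.~Manning, Doc. Math. \textbf{18} (2013), 1045--1087.

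\bibitem{BT}
M.~Belolipetsky and S.~Thomson, \emph{Systoles of hyperbolic manifolds}, Algebr. Geom. Topol. \textbf{11} (2011), 1455--1469.

\bibitem{BHW}
N.~Bergeron, F.~Haglund and D.~Wise, \emph{Hyperplane sections in arithmetic hyperbolic manifolds}, J. Lond. Math. Soc. (2) \textbf{83} (2011), 431--448.

\bibitem{BW}
N.~Bergeron and D.~Wise, \emph{A boundary criterion for cubulation}, Amer. J. Math. \textbf{134} (2012), 843--859.

\bibitem{BoW}
A.~Borel and N.~Wallach, \emph{Continuous cohomology, discrete subgroups, and representations of reductive groups}, second ed., Amer. Math. Soc., 2000.

\bibitem{BY}
A.~Borel and J.~Yang, \emph{The rank conjecture for number fields}, Math. Res. Lett. \textbf{1} (1994), 689--699.

\bibitem{Brooks}
R.~Brooks, \emph{Circle packings and co-compact extensions of Kleinian groups}, Invent. Math. \textbf{86} (1986), 461--469.

\bibitem{CEG}
R.~Canary, D.~Epstein and P.~Green, \emph{Notes on notes of Thurston}, in Analytical and geometric aspects of hyperbolic space, London Math. Soc. Lecture Note Ser. 111, 1987, 3--92.

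\bibitem{DH}
S.~Douba and J.~Huang, \emph{Density of systoles of hyperbolic manifolds}, C. R. Math. Acad. Sci. Paris \textbf{362} (2024).

\bibitem{Dunwoody}
M.~Dunwoody, \emph{Accessibility and groups of cohomological dimension one}, Proc. London Math. Soc. (3) \textbf{38} (1979), 193--215.

\bibitem{Dupont}
J.~Dupont, \emph{Scissors congruences, group homology and characteristic classes}, World Scientific, 2001.

\bibitem{Emery}
V.~Emery, \emph{On volumes of quasi-arithmetic hyperbolic lattices}, Selecta Math. \textbf{23} (2017), 2849--2862.

\bibitem{GPS}
M.~Gromov and I.~Piatetski-Shapiro, \emph{Nonarithmetic groups in Lobachevsky spaces}, Inst. Hautes \'Etudes Sci. Publ. Math. \textbf{66} (1988), 93--103.

\bibitem{Guirardel}
V.~Guirardel, \emph{C\oe ur et nombre d'intersection pour les actions de groupes sur les arbres}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{38} (2005), 847--888.

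\bibitem{Haglund}
F.~Haglund, \emph{Finite index subgroups of graph products}, Geom. Dedicata \textbf{135} (2008), 167--209.

\bibitem{HW}
F.~Haglund and D.~Wise, \emph{Special cube complexes}, Geom. Funct. Anal. \textbf{17} (2008), 1551--1620.

\bibitem{KRS}
A.~Kolpakov, A.~Reid and L.~Slavich, \emph{Embedding arithmetic hyperbolic manifolds}, Math. Res. Lett. \textbf{25} (2018), 1305--1328.

\bibitem{KRiS}
A.~Kolpakov, S.~Riolo and L.~Slavich, \emph{Embedding non-arithmetic hyperbolic manifolds}, Math. Res. Lett. \textbf{29} (2022), 247--274.

\bibitem{MRS}
B.~Martelli, S.~Riolo and L.~Slavich, \emph{Convex plumbings in closed hyperbolic 4-manifolds}, Geom. Dedicata \textbf{212} (2021), 243--259.

\bibitem{Maskit}
B.~Maskit, \emph{Kleinian groups}, Springer, 1988.

\bibitem{Munkres}
J.~Munkres, \emph{Elementary differential topology}, Ann. of Math. Studies 54, Princeton Univ. Press, 1966.

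\bibitem{Scott}
P.~Scott, \emph{Subgroups of surface groups are almost geometric}, J. London Math. Soc. (2) \textbf{17} (1978), 555--565.

\bibitem{SS}
P.~Susskind and G.~Swarup, \emph{Limit sets of geometrically finite hyperbolic groups}, Amer. J. Math. \textbf{114} (1992), 233--250.

\bibitem{Wise}
D.~Wise, \emph{The structure of groups with a quasiconvex hierarchy}, Ann. of Math. Studies 209, Princeton Univ. Press, 2021.

\end{thebibliography}

\end{document}
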